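\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{nb}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{\bf Type I and Type II blow-up at the Sobolev exponent for heat equations without scaling invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $\partial_tu=\Delta u+f(u)$ in dimension $N\ge3$, where $f$ is the Sobolev critical power times a slowly varying factor. The model is $f(u)=|u|^{\frac4{N-2}}u\log^a(2+u^2)$. Assume that $f(u)=o(|u|^{\frac{N+2}{N-2}})$, however slowly, and that $uf'/f$ is eventually nondecreasing. We prove that every blow-up solution, in $\R^N$ or in a smooth bounded domain, blows up at the rate of the ODE $u'=f(u)$. No sign, symmetry or convexity is assumed. For the model this covers every $a<0$. The conclusion is known to fail for $a=0$ and $3\le N\le6$. We show that for every $a>0$ it fails in all dimensions, even for positive radial solutions.
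\end{abstract}

\section{Introduction}

\subsection{Motivation of the problem}

We consider the problem
\begin{equation}\label{gen}
\partial_tu=\Delta u+f(u)\ \text{ in }\Omega\times(0,T),\qquad u=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0\in L^\infty(\Omega),
\end{equation}
where $N\ge3$ and $\Omega$ is $\R^N$ or a smooth bounded domain. The model nonlinearity is
\begin{equation}\label{model}
f(u)=|u|^{p-1}u\log^a(2+u^2),\qquad p>1,\quad a\in\R .
\end{equation}
If the maximal existence time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. Let $v_T$ be the solution of $v'=f(v)$ which tends to $+\infty$ at time $T$. By comparison, $\|u(t)\|_{L^\infty}\ge v_T(t)$ for $t$ close to $T$. The blow-up is of \emph{Type I} if $\|u(t)\|_{L^\infty}/v_T(t)$ stays bounded as $t\to T$, and of \emph{Type II} otherwise.

Below the Sobolev exponent $p_S=\frac{N+2}{N-2}$, all blow-up is of Type I for the pure power. This is due to Giga and Kohn \cite{GK85,GK87} and Giga, Matsui and Sasayama \cite{GMS}. Non-convex domains were treated by Quittner \cite{Q} for positive solutions, and by Miura, Takahashi and Zhanpeisov \cite{MTZ} in general. Hamza and Zaag \cite{HZ} asked whether scaling invariance is needed for such a result. They showed that it is not: for \eqref{model} in $\R^N$ with $p<p_S$, blow-up is of Type I for every $a$. For positive solutions, other nonlinearities of subcritical index are handled in \cite{S,QS24}.

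At $p=p_S$ the pure power equation has the Aubin--Talenti steady states, or bubbles, and these can concentrate. Sign-changing Type II solutions exist for $3\le N\le6$, see \cite{FHV,Sch,DMW,DMWZZ,Har}. Type II blow-up has been excluded for positive solutions which are radial (Matano and Merle \cite{MM04}), or when $N\ge7$ (Wang and Wei \cite{WW}). For $p>p_S$, see \cite{QS26} and its references.

\medskip

This leaves open where the Type I theorem really stops. Does it need a gap in the exponent, or is it enough that $f(u)=o(|u|^{p_S})$? The methods above need the gap. Indeed, for \eqref{model} with $p=p_S$, rescaling leads to the critical equation whatever the value of $a$, so the limit problem has bubbles and may have Type II solutions.

We prove that no gap is needed: any $a<0$ removes all Type II solutions. In the other direction, any $a>0$ produces positive radial Type II solutions. Thus, at the Sobolev exponent, the logarithmic factor decides the type of the blow-up. To our knowledge, this is the first Type I theorem at $p=p_S$ that holds for all solutions. A related question for the wave equation at the conformal exponent, with $a<0$, was studied by Hamza \cite{H}.

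\subsection{Strategy of the proof}

From now on,
\[
p=\frac{N+2}{N-2},\qquad 2^*=p+1,\qquad \alpha=\frac1{p-1}=\frac{N-2}4,\qquad \kappa=\alpha^\alpha .
\]
We always assume that $f\in C^1(\R)$ is odd, positive near $+\infty$, and that
\begin{equation}\label{index}
\ve(u):=p-\frac{uf'(u)}{f(u)}\to0\quad\text{as }u\to+\infty .
\end{equation}
We set $F(u)=\int_0^uf$, and we consider two cases.
\begin{itemize}
\item[$(H_-)$] $\ve$ is nonincreasing for large $u$, and $f(u)/u^p\to0$ as $u\to\infty$.
\item[$(H_+)$] $f>0$ and $\ve\le0$ on $(0,\infty)$. As $u\to\infty$, $f(u)/u^p\to\infty$ and $u^\eta|\ve(u)|\to\infty$ for every $\eta>0$.
\end{itemize}
For \eqref{model}, $\ve(u)=-2au^2/\big((2+u^2)\log(2+u^2)\big)$. Hence $(H_-)$ holds if $a<0$, and $(H_+)$ holds if $a>0$. Condition $(H_-)$ also allows much weaker corrections, such as $|u|^{p-1}u/\log\log(3+u^2)$.

For small $\tau>0$, let $\psi(\tau)$ be the large solution of $f(\psi)/\psi=1/\tau$. Then $v_T(t)\sim\kappa\psi(T-t)$ by Lemma \ref{A1}. Given a \emph{center} $(x_0,t_0)$ with $x_0\in\Omega$, we use the similarity variables
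\begin{equation}\label{scaling}
y=\frac{x-x_0}{\sqrt{t_0-t}},\qquad s=-\log(t_0-t),\qquad u(x,t)=\psi(t_0-t)\,w(y,s).
\end{equation}
The function $w$ is defined on $\Omega_s=e^{s/2}(\Omega-x_0)$, and we extend it by zero. Writing $\psi$ for $\psi(e^{-s})$, we put
\[
g=\frac{f(\psi w)}{f(\psi)},\qquad G=\frac{F(\psi w)}{\psi f(\psi)},\qquad \Lambda(s)=e^{-2\alpha s}\psi^2,\qquad\gamma(s)=\frac{\Lambda'(s)}{\Lambda(s)} .
\]
With $\rho=e^{-|y|^2/4}$, equation \eqref{gen} becomes
\begin{equation}\label{A}
\zeta:=\partial_sw+\frac\gamma2w=\frac1\rho\dv(\rho\nabla w)-\alpha w+g .
\end{equation}
Let $\av h=\int_{\Omega_s}h\rho\,dy$ and $m(y)=N-\frac12|y|^2$. We introduce the functionals
\begin{equation}\label{defL}
E=\Big\langle\frac12|\nabla w|^2+\frac\alpha2w^2-G\Big\rangle,\qquad J=\frac\alpha N\av{mw^2},\qquad L=E+\frac1{2N}J .
\end{equation}
Here $E$ is the Giga--Kohn energy. Two energy levels matter: that of the constant $\kappa$ for the pure power, and that of a bubble. They are
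\[
E_\kappa=\frac1N\alpha\kappa^2(4\pi)^{N/2}=\frac1N\big(\pi(N-2)\big)^{N/2},\qquad E_*=\frac1NS^{N/2}.
\]
The constant $S$ is the best one in $S\|h\|_{L^{2^*}}^2\le\|\nabla h\|^2_{L^2}$. By \cite{T}, $S=\pi N(N-2)\big(\Gamma(\frac N2)/\Gamma(N)\big)^{2/N}$. Since $(\log\Gamma)'(x)<\log x$, we have $\Gamma(N)/\Gamma(\frac N2)<N^{N/2}$. Therefore
\begin{equation}\label{gap}
E_\kappa<E_* .
\end{equation}

A bound on the energy is enough when $p<p_S$, but not here. The key point is that the energy falls to the level $E_\kappa$, however large it is initially.

\begin{thm}[Decay of the energy to the ODE level]\label{t1}
Assume $(H_-)$, and let $u$ be a solution of \eqref{gen} with blow-up time $T<\infty$. For every $\Theta>E_\kappa$ there is $s_1$ such that
\[
L(s)\le\Theta\qquad\text{for all }s\ge s_1\text{ and all centers }(x_0,t_0)\in\Omega\times[T/2,T).
\]
\end{thm}

By \eqref{gap}, not enough energy is left to form a bubble. This gives our main result.

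\begin{thm}[Blow-up rate]\label{t2}
Assume $(H_-)$. Let $\Omega$ be $\R^N$ or any smooth bounded domain, and let $u$ be any solution of \eqref{gen} with blow-up time $T<\infty$. Then there is $K>0$ such that, for $t$ close to $T$,
\[
v_T(t)\le\|u(t)\|_{L^\infty(\Omega)}\le Kv_T(t).
\]
\end{thm}

On the other side of the critical power the conclusion is false.

\begin{thm}[Positive Type II solutions]\label{t3}
Assume $(H_+)$, and let $\Omega$ be $\R^N$ or the unit ball. There is a nonnegative, radially nonincreasing $u_0\in C_c^\infty(\Omega)$ whose solution blows up in finite time, only at the origin, and is of Type II.
\end{thm}

\begin{coro}
Let $N\ge3$, $\Omega=\R^N$ and $f(u)=|u|^{\frac4{N-2}}u\log^a(2+u^2)$.
\begin{itemize}
\item[(i)] If $a<0$, every blow-up solution satisfies, for $t$ close to $T$,
\[
\|u(t)\|_{L^\infty}\le K(T-t)^{-\frac{N-2}4}|\log(T-t)|^{-\frac{a(N-2)}4}.
\]
\item[(ii)] If $a>0$, this estimate fails for some positive radial solution.
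\end{itemize}
\end{coro}

\begin{nb}
The pure power has $\ve\equiv0$. So, by the examples quoted above, the condition $f=o(u^p)$ in $(H_-)$ cannot be replaced by $f=O(u^p)$ when $3\le N\le6$.
\end{nb}

\begin{nb}
We do not know whether the monotonicity of $\ve$ in $(H_-)$ can be replaced by $\ve\ge0$. We also do not determine the exact rate of the solution in Theorem \ref{t3}.
\end{nb}

Let us explain the role of $J$. Its derivative is a time-dependent form of the Pohozaev identity of \cite{GK85}. Adding it to $E$ has two effects. It produces the extra dissipation $\av{|y|^2|\nabla w|^2}$. It also moves a fraction $1/N$ of the error due to the lack of scaling invariance away from $y=0$, which is the only place where energy can concentrate without dissipating. Up to harmless errors, we obtain
\[
L'\le-\frac\gamma N(L-E_\kappa).
\]
Now $\gamma=\Lambda'/\Lambda$ and $\Lambda=(\psi^p/f(\psi))^{2\alpha}$. Hence $\int^\infty\gamma\,ds=\infty$ precisely because $f=o(u^p)$. Unlike in \cite{HZ}, no preliminary polynomial bound on $w$ is used when $\Omega=\R^N$.

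Some ingredients are borrowed. The idea that constants have the lowest nonzero energy appears, for $p>p_S$, in Wang, Wei and Wu \cite{WWW}. Boundary terms in non-convex domains were controlled, in another way, in \cite{BS,MTZ}. The solution of Theorem \ref{t3} is a threshold solution in the sense of \cite{NST}. That such a solution cannot be of Type I when all self-similar profiles are constant was used, for large supercritical powers, in \cite{MM11}.

\medskip

Section \ref{s2} derives the differential inequality for $L$. Section \ref{s3} proves Theorems \ref{t1} and \ref{t2}, and Section \ref{s4} proves Theorem \ref{t3}. Elementary facts on $f$ are collected in the Appendix.

Constants $C,c>0$ never depend on the center. In Section \ref{s2}, $o(1)$ denotes a quantity bounded by a function of $s$ alone which tends to $0$ as $s\to\infty$. By parabolic regularity, $u$, $\nabla u$, $\nabla^2u$, $\partial_tu$ and $\nabla\partial_tu$ are bounded on compact subintervals of $(0,T)$. This justifies the integrations by parts below.

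\section{A differential inequality in similarity variables}\label{s2}

We use the notation
\begin{gather*}
X=\av{|y|^2|\nabla w|^2},\qquad \cR=\av{\zeta^2}+X,\qquad I=\av{|y|^2w^2},\\
B=\av{|wg|},\qquad P=\av{|y|^2|wg|},\qquad \cD=2^*G-wg,\\
Y=\int_{\partial\Omega_s}(y\cdot\nu)|\nabla w|^2\rho\,dS,
\end{gather*}
where $\nu$ is the outer normal, and $Y=0$ if $\Omega=\R^N$. Note that $1/2^*=2\alpha/N$ and $\dv(y\rho)=m\rho$. In particular,
\begin{equation}\label{ibp}
\av{mw^2}=-2\av{w\,y\cdot\nabla w}.
\end{equation}

\subsection{Energy and Pohozaev identities}

\begin{lem}\label{l21}
Let $c_0=\frac1{8N^2}$ and $\omega(y)=1-\frac1N+\frac{|y|^2}{2N^2}$. Then
\begin{equation}\label{Lp}
L'\le-c_0\cR-\gamma L+\alpha\av{\omega\cD}-\frac{N-1}{4N}Y .
\end{equation}
\end{lem}

\begin{proof}
We have $G=e^{-s}\psi^{-2}F(\psi w)$ and $\frac d{ds}\log\psi=\alpha+\frac\gamma2$. Since $1+2\alpha=2^*\alpha$, this gives
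\[
\partial_s\big[G(w(y,s),s)\big]=g\zeta-\gamma G-\alpha\cD .
\]
The boundary $\partial\Omega_s$ moves with velocity $y/2$, which contributes $\frac14Y$ to $E'$. On this boundary $\zeta=-\frac12y\cdot\nabla w$, so the integration by parts of $\av{\nabla w\cdot\nabla\zeta}$ contributes $-\frac12Y$. Using \eqref{A}, we get
\begin{equation}\label{Ep}
E'=-\av{\zeta^2}-\gamma E+\alpha\av\cD-\tfrac14Y .
\end{equation}
Next we multiply \eqref{A} by $(y\cdot\nabla w)\rho$ and by $mw\rho$. With \eqref{ibp}, we find
\begin{align*}
\av{\zeta\,y\cdot\nabla w}&=\big\langle(\tfrac m2-1)|\nabla w|^2\big\rangle+\tfrac\alpha2\av{mw^2}-\av{mG}+\tfrac12Y,\\
\av{mw\zeta}&=-\av{m|\nabla w|^2}-\tfrac N4\av{mw^2}+\av{mwg}.
\end{align*}
Add $1/2^*$ times the second line to the first. The terms $\av{mw^2}$ cancel. The gradient terms add up to $\av{(\frac mN-1)|\nabla w|^2}=-\frac1{2N}X$. Since $J'=\frac1{2^*}\av{mw\zeta}-\gamma J$, we obtain
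\begin{equation}\label{Jp}
J'=-\av{\zeta\,y\cdot\nabla w}-\frac1{2N}X-\gamma J-\frac{2\alpha}N\av{m\cD}+\frac12Y .
\end{equation}
Finally, $\omega=1-m/N^2$ and $\frac1{2N}|\av{\zeta\,y\cdot\nabla w}|\le\frac12\av{\zeta^2}+\frac1{8N^2}X$. So \eqref{Lp} follows from \eqref{Ep} and \eqref{Jp}.
\end{proof}

\subsection{Control of the nonlinear terms}

We write $\cO$ for any quantity whose absolute value is at most $C(\sqrt\cR+\cR)+o(1)$.

\begin{lem}\label{l22}
For $s$ large,
\begin{gather}
\av{(1+|y|^4)w^2}\le C(I+X),\qquad I\le C(1+\cR),\label{e1}\\
P\le\alpha I+\cO,\qquad P\le2N^2E_\kappa+\cO,\label{e2}\\
\av{|\nabla w|^2}+\alpha\av{w^2}=B+\cO,\qquad L=\Big(\frac1N+o(1)\Big)B+\cO.\label{e3}
\end{gather}
If $f(u)=|u|^{p-1}u$, these estimates hold for all $s$, without the terms $o(1)$.
\end{lem}

\begin{proof}
By \eqref{ibp}, $N\av{w^2}\le\frac12I+2\av{w^2}^{1/2}X^{1/2}$. Integrating $\dv(|y|^2y\,w^2\rho)$ gives in the same way
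\[
\tfrac12\av{|y|^4w^2}\le(N+2)I+2\av{|y|^4w^2}^{1/2}X^{1/2}.
\]
This proves the first part of \eqref{e1}.

Multiplying \eqref{A} by $|y|^2w\rho$, we get
\begin{equation}\label{e4}
\av{|y|^2wg}=\alpha I+X+2\av{w\,y\cdot\nabla w}+\av{|y|^2w\zeta}\le\alpha I+C\sqrt{\cR(I+\cR)} .
\end{equation}
On the other hand, we integrate the first inequality of \eqref{a1} against $|y|^2\rho$ over $\R^N$. With $I_\kappa=2N(4\pi)^{N/2}\kappa^2$, this gives
\[
\av{|y|^2wg}\ge\alpha I+\tfrac12(I-I_\kappa)-o(1).
\]
Hence $I\le I_\kappa+C\sqrt{\cR(I+\cR)}+o(1)$. It follows first that $I\le C(1+\cR)$, and then that $I\le I_\kappa+\cO$. By \eqref{a1}, $P=\av{|y|^2wg}+o(1)$. Since $\alpha I_\kappa=2N^2E_\kappa$, \eqref{e2} follows from \eqref{e4}.

Multiplying \eqref{A} by $w\rho$, we get
\[
\av{|\nabla w|^2}+\alpha\av{w^2}=\av{wg}-\av{w\zeta}.
\]
By \eqref{e1} and \eqref{ibp}, both $\av{w\zeta}$ and $J$ are $\cO$. Thus $L=\frac12\av{wg}-\av G+\cO$. We conclude by \eqref{a1}, since $\frac12-\frac1{2^*}=\frac1N$. For the pure power, \eqref{a1} holds without errors.
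\end{proof}

\subsection{The boundary term}

If $\Omega$ is convex, then $Y\ge0$ and this subsection is not needed.

\begin{lem}\label{l23}
Let $\Omega$ be smooth and bounded, and let $t_0\in[T/2,T)$. For $s$ large,
\[
-Y\le Cs^4e^{-s/2}(1+\cR+|L|)+h(s),
\]
where $h\ge0$ depends on the center, but $\int_\sigma^\infty h\,ds\le Ce^{-\sigma}$ for all large $\sigma$.
\end{lem}

\begin{proof}
\emph{Step 1: a global bound.} Let $\Phi(t)=\int_\Omega(1+|\nabla u|^2+|F(u)|)\,dx$, $q=\frac{p+3}2\in(2,2^*)$ and $k=\frac q{q-2}$. By \eqref{index}, $uf-qF\ge c|F|-C$ and $|u|^q\le C(1+|F|)$. The energy $\cE(u)=\int_\Omega(\frac12|\nabla u|^2-F(u))\,dx$ is nonincreasing. Therefore, for $t\ge T/4$,
\[
\frac12\frac d{dt}\int_\Omega u^2=-q\,\cE(u)+\Big(\frac q2-1\Big)\int_\Omega|\nabla u|^2+\int_\Omega(uf-qF)\ge c\,\Phi-C .
\]
Multiply by $(t_0-t)^k$ and integrate by parts over $(T/4,t_0)$. The resulting term $(t_0-t)^{k-1}u^2=\big((t_0-t)^k|u|^q\big)^{2/q}$ is absorbed by Young's inequality. We obtain
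\begin{equation}\label{glob}
\int_{T/4}^{t_0}(t_0-t)^k\Phi(t)\,dt\le C .
\end{equation}

\emph{Step 2: a Rellich identity.} By the exterior ball condition, $(x-x_0)\cdot\nu\ge-C|x-x_0|^2$ for $x\in\partial\Omega$. Hence
\[
-Y\le Ce^{-s/2}\int_{\partial\Omega_s}|y|^2|\nabla w|^2\rho\,dS .
\]
Let $\mathbf n$ be a smooth extension of $\nu$ to $\overline\Omega$, and let $\Xi(y)=|y|^2\rho(y)\,\mathbf n(x_0+e^{-s/2}y)$. We multiply $\Delta w+g=\zeta+\frac12y\cdot\nabla w+\alpha w$ by $\Xi\cdot\nabla w$ and integrate:
\begin{align*}
\frac12\int_{\partial\Omega_s}|y|^2|\nabla w|^2\rho\,dS
&=\int_{\Omega_s}\Big(\zeta+\frac12y\cdot\nabla w+\alpha w\Big)\Xi\cdot\nabla w\\
&\quad+\int_{\Omega_s}\Big(\sum_{i,j}\partial_i\Xi_j\,\partial_iw\,\partial_jw+\big(G-\tfrac12|\nabla w|^2\big)\dv\Xi\Big)\\
&\le C\av{\zeta^2}+C\big\langle(1+|y|^4)(|\nabla w|^2+w^2+|G|)\big\rangle .
\end{align*}
By \eqref{e3} and \eqref{a1}, the region $|y|\le s$ contributes at most $Cs^4(1+\cR+|L|)$ to the last term. The region $|y|\ge s$ contributes at most $Ce^{-s^2/8}e^{Ns/2}\Phi(t_0-e^{-s})$. So we may take $h(s)=Ce^{-s^2/9}\Phi(t_0-e^{-s})$. The bound on $\int_\sigma^\infty h$ follows from \eqref{glob}.
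\end{proof}

\subsection{The differential inequality}

\begin{prop}\label{p24}
Assume $(H_-)$. For $s$ large and all centers in $\Omega\times[T/2,T)$,
\begin{equation}\label{main}
L'\le-\frac\gamma N(L-E_\kappa)+\big(o(1)\gamma+Ce^{-s/4}\big)(1+|L|)+C\beta+h .
\end{equation}
Here $\beta$ is the integrable function of Lemma \ref{A2}, and $h=0$ if $\Omega=\R^N$.
\end{prop}

\begin{proof}
Since $\omega>0$, Lemma \ref{A2} gives $\av{\omega\cD}\le\ve(\psi)\av{\omega G}+C\beta$ and $2\alpha^2\ve(\psi)\le\gamma$. By \eqref{a1}, $G\le\frac{2\alpha}N(1+o(1))|wg|+o(1)$. Using \eqref{e2} and \eqref{e3}, we get
\begin{align*}
\alpha\av{\omega\cD}&\le\gamma\,(1+o(1))\Big[\Big(1-\frac1N\Big)\frac BN+\frac P{2N^3}\Big]+o(1)\gamma+C\beta\\
&\le\gamma\Big[\Big(1-\frac1N\Big)L+\frac{E_\kappa}N+o(1)|L|+\cO\Big]+C\beta .
\end{align*}
Since $\gamma\to0$, we have $\gamma|\cO|\le\frac{c_0}2\cR+o(1)\gamma$ for large $s$. In Lemma \ref{l23}, $Cs^4e^{-s/2}\cR\le\frac{c_0}2\cR$ for large $s$. Inserting these bounds in \eqref{Lp} gives \eqref{main}.
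\end{proof}

\section{Proof of Theorem \ref{t1} and Theorem \ref{t2}}\label{s3}

\subsection{Proof of Theorem \ref{t1}}

Fix $\Theta'\in(E_\kappa,\Theta)$ and let $\ell=(L-\Theta')_+$. For $s$ large and $L\ge\Theta'$, we have
\[
-\frac1N(L-E_\kappa)+o(1)(1+L)\le-\frac1{2N}(L-\Theta').
\]
So, by \eqref{main}, there is $s_0$, independent of the center, with $e^{-s_0}\le T/4$ and
\[
\ell'\le\Big(-\frac\gamma{2N}+Ce^{-s/4}\Big)\ell+h_1\quad\text{for a.e. }s\ge s_0,
\]
where $h_1=Ce^{-s/4}+C\beta+h$. The integrals $\int_\sigma^\infty h_1$ are bounded for $\sigma\ge s_0$ and tend to $0$ as $\sigma\to\infty$, uniformly in the center.

The value $\ell(s_0)$ only involves $u$ at a time in $[T/4,T-e^{-s_0}]$, so it is bounded uniformly in the center. Since $\gamma\ge0$, Gronwall's lemma gives $\ell\le C$ on $[s_0,\infty)$. Applying it again, from any $\sigma\ge s_0$, we get
\[
\ell(s)\le C\Big(\frac{\Lambda(\sigma)}{\Lambda(s)}\Big)^{\frac1{2N}}+C\int_\sigma^\infty h_1\qquad(s\ge\sigma).
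\]
Choose $\sigma$ so that the last term is at most $\frac12(\Theta-\Theta')$. Since $\Lambda(s)\to\infty$, we then have $\ell(s)\le\Theta-\Theta'$ for all $s$ beyond some $s_1$. \qed

\subsection{A Liouville theorem below the energy of a bubble}

In this subsection $H$ is $\R^N$ or an open half-space, and $v$ solves
\begin{equation}\label{crit}
\partial_tv=\Delta v+|v|^{p-1}v\ \text{ in }H,\qquad v=0\ \text{ on }\partial H .
\end{equation}
The functions $w$ and $L$ are those of $v$, with $\psi(\tau)=\tau^{-\alpha}$, and are defined for all $s\in\R$. Now $\gamma=0$, $\cD=0$ and $Y\ge0$. So Lemma \ref{l21} gives $L'\le-c_0\cR$.

\begin{lem}\label{l31}
Let $v$ be a bounded solution of \eqref{crit} on $(-\infty,t_0]$, and let $x_0\in H$. Assume that $\Theta_0:=\sup_sL(s)$ is finite for the center $(x_0,t_0)$.
\begin{itemize}
\item[(i)] We have $\av{w^2}\le C(N)(1+\Theta_0)$ for all $s$.
\item[(ii)] There are $s_j\to-\infty$ and a constant $\bar w$ such that $w(s_j)\to\bar w$ in $L^2_{loc}(\R^N\setminus\{0\})$.
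\item[(iii)] If $\bar w=0$, then $\av{|w(s_j)|^{2^*}}\to N\Theta_0$, and either $v\equiv0$ or $\Theta_0\ge E_*$.
\end{itemize}
\end{lem}

\begin{proof}
Since $v$ and $\nabla v$ are bounded, $w$ and $L$ tend to $0$ as $s\to+\infty$. As $L$ is nonincreasing, $L(s)\to\Theta_0\ge0$ as $s\to-\infty$, and
\begin{equation}\label{diss}
\int_\R\cR\,ds\le\Theta_0/c_0 .
\end{equation}

(i) By \eqref{e1}, both $\av{w^2}$ and $|\frac d{ds}\av{w^2}|=2|\av{w\zeta}|$ are at most $C(1+\cR)$. It suffices to integrate over an interval of length one and to use \eqref{diss}.

(ii) Choose $s_j\to-\infty$ with $\cR(s_j)\to0$. Then $w(s_j)$ is bounded in $L^2_{loc}$, and its gradient tends to $0$ in $L^2_{loc}(\R^N\setminus\{0\})$. A subsequence converges to a constant.

(iii) All limits are taken along $s_j$. By \eqref{e1}, $\av{(1+|y|^4)w^2}$ is bounded, so $\bar w=0$ implies $I\to0$. Lemma \ref{l22} then gives
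\[
\av{w^2}\to0,\qquad P\to0,\qquad B\to N\Theta_0,\qquad\av{|\nabla w|^2}\to N\Theta_0 .
\]
We apply the Sobolev inequality to $w\rho^{1/2}$. On the one hand,
\[
\int|\nabla(w\rho^{1/2})|^2=\big\langle|\nabla w-\tfrac14yw|^2\big\rangle\to N\Theta_0 .
\]
On the other hand, $\rho^{2^*/2-1}\ge1-C|y|^2$, so that $\int|w\rho^{1/2}|^{2^*}\ge B-CP$. Hence $S(N\Theta_0)^{2/2^*}\le N\Theta_0$. This means that $\Theta_0=0$ or $\Theta_0\ge E_*$.

If $\Theta_0=0$, then $\cR\equiv0$ by \eqref{diss}, so $w$ is constant in $y$ and $s$. Since $w\to0$ as $s\to+\infty$, we get $v\equiv0$.
\end{proof}

\begin{prop}\label{p32}
Let $v$ be a bounded solution of \eqref{crit} on $H\times\R$. Assume that, for some $\Theta<E_*$, we have $L(s)\le\Theta$ for all $s\in\R$ and all centers in $H\times\R$. Then $v\equiv0$.
\end{prop}

\begin{proof}
Fix a center $(x_0,t_0)$, and let $s_j$ and $\bar w$ be given by Lemma \ref{l31}. Put $\tau_j=e^{-s_j}$ and let $\sigma>1$. For the center $(x_0,t_0+(\sigma-1)\tau_j)$, the function \eqref{scaling} at the time $t=t_0-\tau_j$ is $\sigma^\alpha w(\sqrt\sigma\,y,s_j)$. By Lemma \ref{l31}(i) for this center and Fatou's lemma,
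\[
\sigma^{2\alpha}\bar w^2\le C(N)(1+\Theta).
\]
Since $\sigma$ is arbitrary, $\bar w=0$. By Lemma \ref{l31}(iii), $v=0$ for $t\le t_0$, and $t_0$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Only the upper bound needs a proof. For $t$ close to $T$, let $M(t)=\|u(t)\|_{L^\infty}$ and $\mathcal M(t)=f(M(t))/M(t)$. If the upper bound fails, then by Lemma \ref{A1} there are $t'_k\to T$ with $(T-t_k')\mathcal M(t_k')\to\infty$.

We use a doubling argument in time, as in \cite{PQS}. Let $U_k$ be the closed interval of length $T-t_k'$ centered at $t_k'$. Let $t_k$ maximize $\mathcal M(t)\operatorname{dist}(t,\partial U_k)$ over $U_k$. Put $d_k=\operatorname{dist}(t_k,\partial U_k)$ and $\lambda_k=\mathcal M(t_k)^{-1/2}$. Then
\[
\lambda_k\to0,\qquad d_k/\lambda_k^2\to\infty,\qquad\mathcal M(t)\le2\lambda_k^{-2}\ \text{ for }|t-t_k|\le d_k/2 .
\]
Let $M_k=M(t_k)=\psi(\lambda_k^2)$. Choose $x_k$ with $|u(x_k,t_k)|\ge M_k/2$, and set
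\[
v_k(x,t)=M_k^{-1}u(x_k+\lambda_kx,\ t_k+\lambda_k^2t).
\]
This function solves $\partial_tv_k=\Delta v_k+f(M_kv_k)/f(M_k)$. For $|t|\le d_k/(2\lambda_k^2)$ it satisfies $|v_k|\le\psi(\lambda_k^2/2)/\psi(\lambda_k^2)\le C$.

By interior and boundary parabolic estimates, $\nabla v_k$ is also bounded, uniformly in space, on every compact time interval. Along a subsequence, the rescaled domains converge to $H$, which is $\R^N$ or a half-space containing $0$. Moreover $v_k\to v$ and $\nabla v_k\to\nabla v$ locally uniformly in $H\times\R$. By Lemma \ref{A1}, $v$ is a bounded solution of \eqref{crit} on $H\times\R$, and $|v(0,0)|\ge\frac12$.

By \eqref{gap}, we can fix $\Theta\in(E_\kappa,E_*)$. Let $(x_0,t_0)\in H\times\R$ and $s\in\R$. Consider the functional $L$ of $u$ with center $(x_k+\lambda_kx_0,\,t_k+\lambda_k^2t_0)$, at the similarity time $s-2\log\lambda_k$. By Theorem \ref{t1}, it is at most $\Theta$ for large $k$. We have $\psi(\lambda_k^2e^{-s})/M_k\to e^{\alpha s}$. So, by Lemma \ref{A1} and dominated convergence, this functional converges to $L(s)$ for $v$ with center $(x_0,t_0)$.

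Proposition \ref{p32} now gives $v\equiv0$, which is a contradiction. \qed

\section{Proof of Theorem \ref{t3}}\label{s4}

We assume $(H_+)$ and write $r=|x|$ and $V(u)=f(u)/u$. The function $V$ increases from $0$ to $\infty$ on $(0,\infty)$. The function $D=2^*F-uf$ satisfies $D'=\ve f$, so it is nonpositive and nonincreasing on $[0,\infty)$. For every $\eta>0$,
\begin{equation}\label{plus}
V(u)\le C_\eta(u^{p-1}+u^{p-1+\eta})\ \text{ for }u>0,\qquad |D(u)|\ge u^{2^*-\eta}\ \text{ for }u\text{ large}.
\end{equation}
Let $\cE(u)=\int_\Omega(\frac12|\nabla u|^2-F(u))\,dx$. Since $uf\ge2^*F\ge0$, Levine's concavity argument \cite{Le} shows that a solution with values in $H^1_0\cap L^\infty$ blows up in finite time if $\cE(u(t))<0$ for some $t$.

\subsection{A threshold solution with small energy}

Let $b=\frac12\min(\alpha,1)$ and
\[
\bar u(x)=\delta_0\min(r^{-2\alpha+b},\,r^{-2\alpha}).
\]

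\begin{lem}\label{l41}
If $\delta_0>0$ is small, every nonnegative solution which lies below $\bar u$ at some time is global.
\end{lem}

\begin{proof}
For $\sigma\in[\alpha,2\alpha]$ we have $-\Delta r^{-\sigma}\ge3\alpha^2r^{-\sigma-2}$. Take $\eta$ in \eqref{plus} such that $(2\alpha-b)(p-1+\eta)<2$. For $\delta_0$ small, we get $V(\bar u)\le3\alpha^2r^{-2}$ and $V(\bar u)\in L^q(\R^N)$ for some $q>N/2$. Thus $\bar u$ is a supersolution, infinite at the origin, and the inequality $u\le\bar u$ persists. Then $u$ solves $\partial_tu=\Delta u+V(u)u$ with a potential bounded in $L^q$, so it cannot blow up.
\end{proof}

Let $\delta\in(0,1)$ be a small number, fixed below. Take a radially nonincreasing $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\varphi=1$ on $B_{1/2}$, and let $\varphi_\lambda=\varphi(\cdot/\lambda)$. With $\mu=\lambda^{2\alpha}A$, we have
\[
\cE(A\varphi_\lambda)\le C\mu^2-c\,\mu^{2^*}\frac{F(A)}{A^{2^*}} .
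\]
Since $F(A)/A^{2^*}\to\infty$, for any given $\mu_0>0$ the right-hand side is negative for all $\mu\ge\mu_0$, provided that $\lambda$ is small. So we can fix $\lambda\in(0,1)$ such that
\begin{equation}\label{small}
\sup_{A>0}\cE(A\varphi_\lambda)\le\frac{\delta^2}{2N}.
\end{equation}

Let $u_A$ be the solution with initial data $A\varphi_\lambda$. It is nonnegative and radially nonincreasing. It is global for small $A$ by Lemma \ref{l41}, and it blows up for large $A$, since its energy is then negative. Define
\[
A^*=\sup\{A:\ u_A\text{ is global}\}\in(0,\infty),\qquad u=u_{A^*}.
\]
By comparison, $u_A$ is global for every $A<A^*$.

\subsection{The threshold solution blows up in finite time}

\begin{lem}\label{l42}
There is $C_1>0$ such that the following holds for all small $\delta$. Let $U\in H^1_0(\Omega)\cap C^2(\overline\Omega)$ be nonnegative and radially nonincreasing. Assume that $\Delta U+f(U)=\xi$, with $\|\nabla U\|_{L^2}\le\delta$ and $\|\xi\|_{L^2}\le\delta$. Then
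\[
U\le C_1\delta\min(r^{-2\alpha+b},\,r^{-2\alpha}).
\]
\end{lem}

\begin{proof}
Put $r=e^\sigma$, $z(\sigma)=r^{2\alpha}U(r)$ and $k(\sigma)=r^{2\alpha+2}\xi(r)$. Then
\begin{equation}\label{EF}
z''-4\alpha^2z+r^2V(U)z=k,\qquad\int(z'^2+z^2+e^{-2\sigma}k^2)\,d\sigma\le C\delta^2 .
\end{equation}
In particular $z\le C\delta$, which is the claim for $r\ge1$.

Let $r_0$ be the largest $r\in(0,1]$ with $r^2V(U(r))\ge3\alpha^2$, and let $r_0=0$ if there is none. By \eqref{plus} and $U\le C\delta r^{-2\alpha}$, we have $r_0\to0$ as $\delta\to0$, uniformly in $U$. For $r_0<r<1$ we have $-z''+\alpha^2z\le|k|$. The maximum principle gives
\begin{align}
z(\sigma)&\le C\delta\Big[\Big(\frac{r_0}r\Big)^\alpha+r^\alpha\Big]+\frac1{2\alpha}\int_{-\infty}^0e^{-\alpha|\sigma-\sigma'|}|k(\sigma')|\,d\sigma'\nonumber\\
&\le C\delta\Big[\Big(\frac{r_0}r\Big)^\alpha+r^b\Big].\label{zb}
\end{align}
In the last step we used the Cauchy--Schwarz inequality, \eqref{EF}, and the bound $e^{\sigma'}\le e^{b\sigma}e^{b|\sigma-\sigma'|}$ for $\sigma'\le0$. It remains to show that $r_0=0$.

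Assume that $r_0>0$. The Pohozaev function $\mathcal P=\frac12z'^2-2\alpha^2z^2+r^NF(U)$ satisfies
\[
\mathcal P'=2\alpha r^ND(U)+kz',\qquad \mathcal P(-\infty)=0,\qquad\mathcal P\ge-2\alpha^2z^2 .
\]
We integrate up to $\sigma_1=\frac12\log r_0$. Since $D\le0$, \eqref{EF} and \eqref{zb} give
\begin{equation}\label{up}
2\alpha\int_0^{r_0}|D(U)|\,r^{N-1}dr\le2\alpha^2z(\sigma_1)^2+\int_{-\infty}^{\sigma_1}|kz'|\,d\sigma\le Cr_0^{\,b}.
\end{equation}
On the other hand, $V(U(r_0))\ge3\alpha^2r_0^{-2}$. By \eqref{plus}, for any $\eta>0$ we have $U(r_0)\ge r_0^{-2\alpha+\eta}$ once $r_0$ is small. As $U\ge U(r_0)$ on $B_{r_0}$ and $2\alpha\,2^*=N$, the left-hand side of \eqref{up} is at least
\[
c\,r_0^N\,U(r_0)^{2^*-\eta}\ge c\,r_0^{(2^*+2\alpha)\eta}.
\]
Fix $\eta$ with $(2^*+2\alpha)\eta<b$. For $\delta$ small, $r_0$ is small and this contradicts \eqref{up}.
\end{proof}

We now fix $\delta$ so small that Lemma \ref{l42} applies and $2C_1\delta\le\delta_0$.

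\begin{prop}
The solution $u$ blows up in finite time.
\end{prop}

\begin{proof}
Assume that $u$ is global. Then $\cE(u(t))\ge0$ for all $t$, so $\int_0^\infty\|\partial_tu\|_{L^2}^2dt<\infty$. Hence $\|u(t)\|_{L^2}^2\le C(1+t)$, and there are $t_j\to\infty$ with $t_j\|\partial_tu(t_j)\|_{L^2}^2\to0$. At these times,
\[
\int_\Omega\big(|\nabla u|^2-uf(u)\big)=-\int_\Omega u\,\partial_tu\to0 .
\]
Since $F\le uf/2^*$, this and \eqref{small} give $\limsup_j\frac1N\|\nabla u(t_j)\|_{L^2}^2\le\frac{\delta^2}{2N}$. So Lemma \ref{l42} applies to $U=u(t_j)$ for some large $j$, and yields $u(t_j)\le\frac12\bar u$.

As $A\to A^*$, we have $u_A(t_j)\to u(t_j)$ in $L^\infty\cap H^1$. Radial functions satisfy $r^{2\alpha}|U(r)|\le C\|\nabla U\|_{L^2}$. Therefore $u_A(t_j)\le\bar u$ for some $A>A^*$. By Lemma \ref{l41}, this $u_A$ is global, which contradicts the definition of $A^*$.
\end{proof}

\subsection{The blow-up is of Type II}

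Let $T$ be the blow-up time of $u$. We first claim that
\begin{equation}\label{kap}
u(x,t)\le2\psi(c|x|^2)\qquad\text{for }0<|x|\le1,\ 0\le t<T .
\end{equation}
We use Kaplan's method \cite{K}. Let $A<A^*$ and $0<r\le1$. Let $\phi>0$ be the first Dirichlet eigenfunction of $B_r$, with eigenvalue $\lambda_1r^{-2}$ and $\int\phi=1$. Put $\theta(t)=\int u_A\phi$. Since $V$ is increasing, $f(u_A)\ge V(\theta/2)(u_A-\theta/2)$. Hence
\[
\theta'\ge\theta\Big(\frac12V(\theta/2)-\lambda_1r^{-2}\Big).
\]
As $u_A$ is global, $V(\theta/2)\le2\lambda_1r^{-2}$ at all times. Since $u_A(r,t)\le\theta(t)$, we obtain \eqref{kap} by letting $A\to A^*$. In particular, the origin is the only blow-up point.

Assume now that $u$ is of Type I. Then $c\psi(T-t)\le u(0,t)\le C\psi(T-t)$ for $t$ close to $T$. By Lemma \ref{A1} and parabolic estimates, along a sequence $\lambda_k\to0$ the functions
\[
u(\lambda_kx,\,T+\lambda_k^2t)/\psi(\lambda_k^2)
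\]
converge to a solution $v\ge0$ of \eqref{crit} on $\R^N\times(-\infty,0)$. With \eqref{kap}, it satisfies
\[
v(0,t)\ge c|t|^{-\alpha},\qquad v\le C\min(|t|^{-\alpha},|x|^{-2\alpha}),\qquad|\nabla v|\le C|t|^{-\alpha-\frac12}.
\]
For the center $(0,-1)$, the functions $w$ and $\nabla w$ are therefore bounded, and Lemma \ref{l31} applies. Since $w\le C|y|^{-2\alpha}$, the constant $\bar w$ is zero. Since $w$ is bounded, $\av{|w(s_j)|^{2^*}}\to0$. By Lemma \ref{l31}(iii), $\Theta_0=0$ and $v=0$ for $t\le-1$. This contradicts $v(0,t)>0$, and Theorem \ref{t3} is proved. \qed

\appendix
\section{Elementary estimates on the nonlinearity}

\begin{lem}\label{A1}
Assume \eqref{index}. As $\tau\to0$, $\psi(\sigma\tau)/\psi(\tau)\to\sigma^{-\alpha}$ locally uniformly in $\sigma>0$, and $v_T(T-\tau)\sim\kappa\psi(\tau)$. As $s\to\infty$, $g\to|w|^{p-1}w$ and $G\to|w|^{2^*}/2^*$ uniformly for bounded $w$. Moreover, uniformly in $w\in\R$,
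\begin{equation}\label{a1}
\begin{gathered}
wg\ge\alpha w^2+\tfrac12(w^2-\kappa^2)-o(1),\qquad|wg|\le wg+o(1),\\
\Big|G-\frac{wg}{2^*}\Big|\le o(1)(1+|wg|).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
The logarithmic derivative of $f(u)/u$ with respect to $\log u$ is $p-1-\ve(u)$, which tends to $1/\alpha$. This gives the limits of $\psi(\sigma\tau)/\psi(\tau)$, $g$ and $G$. It also gives $wg\ge|w|^{(p+3)/2}$ for $|w|\ge1$ and $s$ large. By l'H\^opital's rule,
\[
\int_u^\infty\frac{dv}{f(v)}\sim\frac{\alpha u}{f(u)},\qquad F(u)\sim\frac{uf(u)}{2^*}\qquad(u\to\infty).
\]
The first equivalence gives that of $v_T$. The second gives $|F-uf/2^*|\le\eta|uf|+C_\eta$ for every $\eta>0$. We also have $uf\ge-C$. Dividing these two bounds by $\psi f(\psi)\to\infty$ gives the last two estimates in \eqref{a1}.

Finally, $|w|^{2^*}\ge\alpha w^2+\frac12(w^2-\kappa^2)$, because the right-hand side is the tangent at $w^2=\kappa^2$ to a convex function of $w^2$. The first estimate in \eqref{a1} follows from this for bounded $w$, and from $wg\ge|w|^{(p+3)/2}$ for large $|w|$.
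\end{proof}

\begin{lem}\label{A2}
Assume $(H_-)$. For large $s$ we have $0\le2\alpha^2\ve(\psi)\le\gamma$. As $s\to\infty$, $\gamma\to0$ and $\Lambda\to\infty$. Moreover, there is a function $\beta(s)\ge0$, integrable near $+\infty$, such that
\[
\cD\le\ve(\psi)G+\beta(s)\qquad\text{for all }w\in\R .
\]
\end{lem}

\begin{proof}
Since $f(\psi)/\psi=e^s$, we have $\frac d{ds}\log\psi=(p-1-\ve(\psi))^{-1}$. Hence
\[
\gamma=\frac{2\alpha^2\ve(\psi)}{1-\alpha\ve(\psi)},\qquad\Lambda=\Big(\frac{\psi^p}{f(\psi)}\Big)^{2\alpha},
\]
and the first claims follow.

Fix $u_*$ so large that, on $[u_*,\infty)$, $f$ is positive and increasing, and $\ve$ is nonincreasing with $0\le\ve<p-1$. The measure $\mu=-d\ve$ on $[u_*,\infty)$ is nonnegative and finite. Let $D=2^*F-uf$ and $\psi\ge u_*$. The even function $D-\ve(\psi)F$ is bounded on $[-u_*,u_*]$. For $u\ge u_*$, its derivative is $(\ve(u)-\ve(\psi))f(u)$, which is nonnegative before $\psi$ and nonpositive after. So, for all $u\in\R$, Fubini's theorem gives
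\[
D(u)-\ve(\psi)F(u)\le C+\int_{u_*}^\psi\big(\ve(v)-\ve(\psi)\big)f(v)\,dv\le C+\int_{u_*}^\psi vf(v)\,d\mu(v).
\]
Let $\beta(s)$ be the right-hand side divided by $\psi f(\psi)=e^s\psi^2$. If $s_v$ is defined by $\psi(e^{-s_v})=v$, then $vf(v)/(\psi f(\psi))\le e^{s_v-s}$ for $s\ge s_v$. Therefore
\[
\int^\infty\beta\,ds\le C+\mu([u_*,\infty))<\infty .\qedhere
\]
\end{proof}

\end{document}
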